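\documentclass[10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H^{d-1}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ri}{\mathrm i}
\newcommand{\rd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title{Sharp Courant, B\'ezout, and nodal-volume bounds for sums of Laplace eigenfunctions on smooth manifolds, modulo $O(k^{-\infty})$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sums of Laplace eigenfunctions of frequency at most $k$ have long been expected to behave like polynomials of degree $k$. For $C^\infty$ metrics, the extended Courant property and Yau's upper bound on nodal volume, which express this expectation, are both false. Buhovsky, Payette, Polterovich, Polterovich, Shelukhin, and Stojisavljevi\'c showed that Courant and B\'ezout bounds of order $k^d$ hold if oscillations below a threshold $\delta$ are ignored, with constants that grow like a power of $1/\delta$.

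This paper determines how small the threshold can be. On any smooth compact $d$-manifold, and for $\delta=k^{-A}$ with $A$ arbitrary, we prove Courant and B\'ezout bounds of order $k^d$ and a nodal-volume bound of order $k$. The leading constants depend only on the dimension and the volume. For common zeros and nodal volume they are optimal in every dimension. For nodal domains on surfaces the optimal bound is the Weyl term, so the extended Courant property holds asymptotically with constant one. Yau's bound holds for every level set of an eigenfunction at height at least $k^{-A}$. For any threshold that decays superalgebraically, the Courant bound fails for generic metrics.
\end{abstract}

\section{Introduction}

\subsection{Context}

Let $M$ be a compact Riemannian manifold of dimension $d\ge2$, and let $f$ be an $L^2$-normalised linear combination of Laplace eigenfunctions with eigenvalues at most $k^2$. On the round sphere, $f$ is a polynomial of degree about $k$. Three classical problems ask how much of real algebraic geometry survives on a general manifold.
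\begin{itemize}
\item[(i)] \emph{Nodal domains.} The extended Courant property, or Courant--Herrmann conjecture, asserts that a combination of the first $m$ eigenfunctions has at most $m$ nodal domains; see \cite{Ar:11} for its history. It was disproved by Viro \cite{Vi:79}. On smooth surfaces the number of nodal domains can be arbitrarily large \cite{BeChHe:22}, or even infinite \cite{BuLoSo:20}.
\item[(ii)] \emph{Common zeros.} Arnold asked for an analogue of B\'ezout's theorem for eigenfunctions \cite[Problem 2003-10]{Ar:04}. Averages on homogeneous spaces were studied in \cite{AkKa:17}.
\item[(iii)] \emph{Nodal volume.} Yau conjectured that the zero set of an eigenfunction has measure comparable to $k$. For analytic metrics the upper bound was proved in \cite{DoFe:88}, and extended to sums of eigenfunctions in \cite{JeLe:99}. For smooth metrics there is a polynomial bound \cite{Lo:18}, but the recent preprint \cite{Op:26} gives a smooth metric for which the conjectured upper bound fails by a power of $k$.
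\end{itemize}

A way round the counterexamples to (i) is to disregard small oscillations. This was done on surfaces in \cite{PoSo:07}, \cite{PoPoSt:19}, and in all dimensions in \cite{BPPPSS}. The coarse Courant theorem of \cite{BPPPSS} states that, on a closed manifold and for each integer $s>d/2$, the number of nodal domains on which $|f|$ exceeds $\delta$ is at most
\begin{equation}\label{eq:old}
C_s\,\delta^{-d/s}k^d+C_s .
\end{equation}
The coarse B\'ezout theorem of \cite{BPPPSS} has the same form. These are the closest results to ours that we know.

The bound \eqref{eq:old} has the algebraic order $k^d$ only for fixed $\delta$. For $\delta=k^{-A}$ it gives $k^{d+\eps}$, and in neither case does it identify a constant. Two questions therefore remain. How small can $\delta$ be before the algebraic bounds fail? What are the best constants when they hold?

\subsection{Informal statement and discussion of the main results}

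\paragraph{The main results.}
Let $W(k)$ be the Weyl term, and let $\delta=k^{-A}$ for any fixed $A>0$. We show that, once everything below the threshold $\delta$ is discarded,
\begin{itemize}
\item the largest possible number of nodal domains lies asymptotically between $W(k)$ and $\frac12d!\,W(k)$, and so is asymptotic to $W(k)$ on surfaces (Theorem \ref{thm:courant});
\item the largest possible number of common zeros of $d$ sums is asymptotic to $d!\,W(k)$ (Theorem \ref{thm:bezout});
\item the largest possible nodal volume is asymptotic to an explicit multiple of $\Vol(M)\,k$ (Theorem \ref{thm:volume}).
\end{itemize}
For a single eigenfunction, the whole of every level set at height at least $k^{-A}$ has measure $O(k)$ (Theorem \ref{thm:level}). Finally, the Courant bound does not extend to any prescribed threshold that is $O(k^{-\infty})$ (Theorem \ref{thm:threshold}).

\paragraph{Overview of the ideas behind the upper bounds.}
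Bounding the topology of a smooth function by that of an algebraic approximant is an idea of Yomdin \cite{Yo:85}. The proof of \eqref{eq:old} uses polynomials of fixed degree on small cubes. The cubes must shrink below the wavelength as $\delta$ decreases, and this causes the loss in $\delta$.

We instead use cubes of side $k^{-1/4}$, which contain many wavelengths. On each cube we multiply $f$ by a cut-off and split its Fourier series just above frequency $k$. The operators $-\Delta-\mu$, $\mu\le k^2$, are semiclassically elliptic on the high frequencies, so the high-frequency part is $O(k^{-\infty})$. The low-frequency part is a trigonometric polynomial, and the total number of its coefficients, summed over the cubes, is $(1+o(1))W(k)$. Higher accuracy therefore costs nothing at leading order. The Bernstein--Kouchnirenko theorem then converts phase-space volume into a count of zeros.

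Cutting off in space, truncating in frequency, and controlling the remainder by semiclassical ellipticity is the technique used for Helmholtz solutions in \cite{LaSpWu:22}. We need the elliptic estimate (see \cite[Appendix E]{DyZw:19}) on shrinking sets, and prove this version directly in Lemma \ref{lem:elliptic}.

\paragraph{Why are the constants attained?}
The zero set of a product of sines is an arrangement of hyperplanes, and its spectrum lies in a zonotope. Such functions attain the algebraic bounds, and a ball is a limit of zonotopes. The link between hyperplane arrangements and zonoids is classical in stochastic geometry \cite{ScWe:08}. The same elliptic estimate transplants these functions to $M$.

\paragraph{What is not proved.}
For $d\ge3$ we do not determine the best constant for nodal domains. Our lower bounds concern sums of eigenfunctions, and the best constants for single eigenfunctions may be smaller. The lower bound for nodal domains is for the count $\nu$ of Definition \ref{def:counts}, which regards two regions as separate if they are joined only through points where $|f|\le\delta$.

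\paragraph{Outline of the paper.}
The notation is fixed in \S\ref{sec:form} and the results are stated in \S\ref{sec:results}. The classical facts that we use are collected in \S\ref{sec:recap}. The upper bounds are proved in \S\ref{sec:upper}, the lower bounds in \S\ref{sec:lower}, and the optimality of the threshold in \S\ref{sec:threshold}.

\section{Formulation of the problem}\label{sec:form}

\subsection{The eigenvalue problem}

Let $(M,g)$ be a compact, connected, $C^\infty$ Riemannian manifold of dimension $d\ge2$, with smooth and possibly empty boundary. On $\partial M$ we impose either the Dirichlet or the Neumann condition. Let $(\phi_j)$ be a real orthonormal basis of eigenfunctions, with $-\Delta\phi_j=\mu_j\phi_j$ and $\mu_1\le\mu_2\le\cdots$, and let
\[
\cB_k:=\Big\{\sum_{\mu_j\le k^2}c_j\phi_j\ :\ c_j\in\R,\ \sum c_j^2\le1\Big\},
\qquad
W(k):=\frac{\omega_d\Vol(M)}{(2\pi)^d}\,k^d ,
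\]
where $\omega_d$ is the volume of the unit ball in $\R^d$. Weyl's law states that $\#\{j:\mu_j\le k^2\}=(1+o(1))W(k)$.

We view $M$ as a subset of a closed Riemannian $d$-manifold $\widetilde M$. Functions are extended to $\widetilde M$ by Seeley's operator \cite{Se:64}, which is linear and bounded on every $C^j$. Elliptic regularity and Sobolev embedding give
\begin{equation}\label{eq:deriv}
\|f\|_{C^j(\widetilde M)}\le C_j\,k^{j+d+1}\qquad\text{for all } f\in\cB_k,\ k\ge1,\ j\ge0 .
\end{equation}

\subsection{The quantities to be bounded}

\begin{definition}[Counts above a threshold]\label{def:counts}
Let $\delta>0$, let $f,f_1,\dots,f_d\in C^\infty(M;\R)$, and let $\mathbf f=(f_1,\dots,f_d)$.
\begin{itemize}
\item $m_0(f,\delta)$ is the number of components of $\{f\ne0\}$ containing a point where $|f|>\delta$.
\item $\nu(f,\delta)$ is the number of components of $\{|f|>\delta\}$ containing a point where $|f|>2\delta$.
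\item $Z(\mathbf f,\delta)$ is the number of points where $\mathbf f=0$ and $|\rd f_1\wedge\dots\wedge\rd f_d|\ge\delta$.
\item $z_0(\mathbf f,\delta)$ is the number of components of $\{|\mathbf f|<\delta\}$ containing a zero of $\mathbf f$.
\item $V(f,\delta):=\cH(\{f=0,\ |\nabla f|\ge\delta\})$, where $\cH$ is Hausdorff measure.
\end{itemize}
\end{definition}

The counts $m_0$ and $z_0$ are those of \cite{BPPPSS}. Distinct nodal domains cannot meet the same component of $\{|f|>\delta\}$, and so
\begin{equation}\label{eq:m0nu}
m_0(f,2\delta)\le\nu(f,\delta).
\end{equation}
We write $\beta_d$ for the mean of $|e_1|$ over unit vectors $e\in\R^d$; thus $\beta_2=2/\pi$ and $\beta_3=1/2$.

\section{Statement of the main results}\label{sec:results}

In Theorems \ref{thm:courant}--\ref{thm:level}, $A>0$ is arbitrary and $k$ is sufficiently large. The constants $C$, the lower bound on $k$, and the terms $o(1)$ as $k\to\infty$ depend only on $(M,g)$ and $A$.

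\begin{theorem}[Nodal domains]\label{thm:courant}
\[
(1-o(1))\,W(k)\ \le\ \sup_{f\in\cB_k}\nu(f,k^{-A})\ \le\ \frac{d!}{2}\,W(k)+Ck^{d-1/5}.
\]
\end{theorem}

Taking $d=2$ and $k^2=\mu_m$, and using \eqref{eq:m0nu} and Weyl's law, we obtain the following.

\begin{corollary}[The extended Courant property on surfaces]
Let $d=2$ and $A>0$. Every normalised linear combination $f$ of the first $m$ eigenfunctions has at most $(1+o(1))\,m$ nodal domains on which $|f|$ exceeds $m^{-A}$, uniformly in $f$ as $m\to\infty$.
\end{corollary}

\begin{theorem}[Common zeros]\label{thm:bezout}
\[
(1-o(1))\,d!\,W(k)\ \le\ \sup_{\mathbf f\in(\cB_k)^d}Z(\mathbf f,k^{-A})\ \le\ d!\,W(k)+Ck^{d-1/5}.
\]
Moreover, $z_0(\mathbf f,k^{-A})\le 2^{d-1}d!\,W(k)+Ck^{d-1/5}$ for all $\mathbf f\in(\cB_k)^d$.
\end{theorem}

\begin{theorem}[Nodal volume]\label{thm:volume}
\[
(1-o(1))\,\frac{\Vol(M)}{\pi\beta_d}\,k\ \le\ \sup_{f\in\cB_k}V(f,k^{-A})\ \le\ \frac{\Vol(M)}{\pi\beta_d}\,k+Ck^{4/5}.
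\]
\end{theorem}

Hence, in any counterexample to Yau's upper bound, the excess nodal volume lies where the gradient of the normalised eigenfunction is smaller than every power of $k$.

\begin{theorem}[Yau's bound for level sets]\label{thm:level}
If $\phi$ is a normalised eigenfunction with eigenvalue $k^2$, then
\[
\cH(\{\phi=t\})\le Ck\qquad\text{for all } t \text{ with } |t|\ge k^{-A}.
\]
\end{theorem}

\begin{theorem}[The threshold cannot be lowered]\label{thm:threshold}
Let $M$ be closed, and let $\delta(k)>0$ satisfy $k^A\delta(k)\to0$ for every $A$. There is a residual set of $C^\infty$ metrics on $M$ for which $\sup_{f\in\cB_k}m_0(f,\delta(k))$ is not $O(k^A)$ as $k\to\infty$, for any $A$.
\end{theorem}

\section{Recap of relevant results about zeros, critical points, and zonotopes}\label{sec:recap}

\paragraph{The Bernstein--Kouchnirenko theorem \cite{Be:75}, \cite{Ko:76}.}
Suppose that $d$ Laurent polynomials in $d$ variables have all their exponents in a convex body $E\subset\R^d$. Then they have at most $d!\,|E|$ isolated common zeros in $(\mathbb C\setminus\{0\})^d$.

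\paragraph{The area formula on a flat torus.}
Let $S$ be a Borel subset of a $C^1$ hypersurface, with unit normal $n$, in a flat torus of volume $v$. Suppose that the geodesics with unit tangent $e$ are closed, of length $L$, and that each meets $S$ in at most $N$ points. The quotient by these geodesics has volume $v/L$, and so
\begin{equation}\label{eq:area}
\int_S|n\cdot e|\,\rd\cH\le Nv/L .
\end{equation}

\paragraph{Morse inequalities.}
Suppose that $F\in C^\infty(M)$ has no critical point on $\partial M$, and that the critical points of $F$ and of $F|_{\partial M}$ are nondegenerate. The homology of $M$ is then computed by a complex with the following generators in degree $j$ \cite{La:11}: the critical points of $F$ of index $j$, and those of $F|_{\partial M}$ of index $j$ at which $F$ increases inwards.

Let $c_j$ be the number of critical points of $F$ of index $j$, and let $b$ be the total number of critical points of $F|_{\partial M}$. If $d=2$, the Euler characteristic gives $c_0+c_2\le c_1+b+2$. If $d\ge3$, connectedness gives $c_0\le c_1+b+1$, and the same bound for $-F$ gives $c_d\le c_{d-1}+b+1$. In both cases
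\begin{equation}\label{eq:morse}
c_0+c_d\le\frac12\sum_{j=0}^dc_j+b+1 .
\end{equation}

\paragraph{Zonotopes.}
For $w_1,\dots,w_s\in\R^d$, the set $\mathcal Z=\sum_j[-w_j,w_j]$ has support function $e\mapsto\sum_j|w_j\cdot e|$, and by \cite{Sh:74} its volume is
\begin{equation}\label{eq:zonotope}
|\mathcal Z|=2^d\sum_{j_1<\dots<j_d}|\det(w_{j_1},\dots,w_{j_d})| .
\end{equation}

\section{Proof of the upper bounds in Theorems \ref{thm:courant}--\ref{thm:level}}\label{sec:upper}

\subsection{Step 0: The covering by cubes}

Cover $\widetilde M$ by finitely many coordinate balls $U_i$, each with closure inside a chart, and let $M_i:=(M\cap U_i)\setminus\bigcup_{j<i}U_j$. Put
\[
h:=k^{-1/4},\qquad \ell:=k^{-1/2}.
\]
Tile the $i$th chart by closed cubes of side $h$ and keep those that meet $M_i$. Let $\cQ$ be the collection of all the cubes so obtained. The boundary of $M_i$ lies in finitely many smooth compact hypersurfaces, so the cubes within distance $O(h)$ of it have total volume $O(h)$.

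For $Q\in\cQ$, let $Q_j$ be the concentric cube of side $h+2j\ell$. Let $|\cdot|_Q$ be the norm on vectors or covectors obtained by freezing $g$ at the centre of $Q$. Identifying opposite faces of $Q_3$ gives a torus $\T_Q$ with this flat metric; we denote its volume by $v_Q$.

We call $Q$ an \emph{interior cube} if $Q_3\subset M\setminus\partial M$, and a \emph{boundary cube} otherwise. Set
\[
K_Q:=\begin{cases}(1+C_0h)\,k&\text{for interior cubes},\\ k^{1+1/(20d)}&\text{for boundary cubes}.\end{cases}
\]
The metric varies by $O(h)$ on $Q_3$. We can therefore fix $C_0$ such that, for interior cubes and large $k$,
\begin{equation}\label{eq:ellip}
|\xi|_{g(x)}^2-k^2\ge h\,|\xi|_Q^2\qquad\text{for all }x\in Q_3\text{ and }|\xi|_Q\ge K_Q .
\end{equation}
Since $\ell/h=h$, the sum of $v_Q$ over interior cubes is at most $\Vol(M)+O(h)$, and its sum over boundary cubes is $O(h)$. Hence
\begin{equation}\label{eq:sum}
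\sum_{Q\in\cQ}v_QK_Q^{\,j}\le\Vol(M)\,k^j+Ck^{j-1/5}\qquad\text{for }1\le j\le d .
\end{equation}

\subsection{Step 1: The high-frequency component is negligible}

\begin{lemma}[Elliptic estimate]\label{lem:elliptic}
Let $Q$ be an interior cube, and let $a$ be smooth and supported in $Q_3$, with $|\partial^\alpha a|\le C_\alpha k^{|\alpha|/2}$ for all $\alpha$. Let $\phi$ be a normalised eigenfunction with eigenvalue $\mu$, let $\xi\in\R^d$, and put $R:=k+|\xi|+\sqrt\mu$. Suppose that
\[
\big||\xi|_{g(x)}^2-\mu\big|\ge c\,k^{-1/4}R^2\quad\text{on the support of }a .
\]
Then, for every $J$,
\[
\Big|\int_M\phi\,a\,e^{\ri x\cdot\xi}\,\rd\!\Vol\Big|\le C_J'R^{-J},
\]
where $C'_J$ depends only on $J$, $g$, $c$, and the constants $C_\alpha$.
\end{lemma}

\begin{proof}
Let $p:=|\xi|_{g(x)}^2-\mu$. For any smooth $b$,
\[
(-\Delta-\mu)\big(be^{\ri x\cdot\xi}\big)=(pb+L_\xi b)\,e^{\ri x\cdot\xi},
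\qquad
L_\xi b:=-2\ri g^{ij}\xi_i\partial_jb-\ri\,\Delta(x\cdot\xi)\,b-\Delta b .
\]
Take $b=a/p$. The left-hand side is orthogonal to $\phi$, because $b$ is supported away from $\partial M$. The integral is therefore unchanged when $a$ is replaced by $-L_\xi(a/p)$.

We have $|\partial^\alpha p|\le CR^2$, and hence $|\partial^\alpha(1/p)|\le Ck^{(1+|\alpha|)/4}R^{-2}$ on the support of $a$. Thus $L_\xi(a/p)$ satisfies derivative bounds of the same form as $a$, multiplied by
\[
k^{1/4}R^{-2}\big(Rk^{1/2}+k\big)\le 2R^{-1/4}.
\]
Repeat this $4J$ times and apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{definition}[Families of bandwidth $\rho$]\label{def:band}
A family $(\cG_k)$ of subsets of $C^\infty(\widetilde M;\R)$ has \emph{bandwidth} $\rho\ge1$ if the following two conditions hold.

(a) There is $A_0$ such that $\|F\|_{C^j}\le C_jk^{j+A_0}$ for all $j$ and all $F\in\cG_k$.

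(b) Given $B>0$, for all sufficiently large $k$, all $F\in\cG_k$, and all $Q\in\cQ$, there is a real trigonometric polynomial $T$ on $\T_Q$, with frequencies in $\{|\xi|_Q\le\rho K_Q\}$, such that $\|F-T\|_{C^2(Q_2)}\le k^{-B}$.
\end{definition}

The sum of two families of bandwidth $\rho$ has bandwidth $\rho$. By (a), the product of two families of bandwidth $1$ has bandwidth $2$.

\begin{lemma}[Local decomposition]\label{lem:decomp}
The family $(\cB_k)$ has bandwidth $1$, and so does any fixed bounded subset of $C^\infty(\widetilde M;\R)$. For boundary cubes, (b) is a consequence of (a).
\end{lemma}

\begin{proof}
Condition (a) holds for $\cB_k$ by \eqref{eq:deriv}. Choose a real cut-off $\chi$, supported in the interior of $Q_3$ and equal to one on $Q_2$, with $|\partial^\alpha\chi|\le C_\alpha k^{|\alpha|/2}$. Expand $\chi F=\sum_\xi\gamma(\xi)e^{\ri x\cdot\xi}$ on $\T_Q$, and let $T$ be the sum of the terms with $|\xi|_Q\le K_Q$. The frequencies form a lattice of spacing at least one. It therefore suffices to show that $|\gamma(\xi)|\le C_J|\xi|^{-J}$ for all $J$ when $|\xi|_Q>K_Q$.

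For a boundary cube, (a) and integration by parts give $|\gamma(\xi)|\le C_jk^{A_0}(k/|\xi|)^j$. This is enough, because $K_Q=k^{1+1/(20d)}$. For $F$ in a fixed bounded set we similarly obtain $|\gamma(\xi)|\le C_j(k^{1/2}/|\xi|)^j$, which is enough on every cube.

Finally, let $Q$ be interior and $F=\sum c_j\phi_j\in\cB_k$. By \eqref{eq:ellip}, Lemma \ref{lem:elliptic} applies to each $\phi_j$, with $a=\chi/\sqrt{\det g}$ and $R$ comparable to $|\xi|$. The remaining factors, $\sum|c_j|\le Ck^{d/2}$ and $|Q_3|^{-1}\le k^{d/4}$, are absorbed by increasing $J$.
\end{proof}

\subsection{Step 2: Counting zeros in one cube}

\begin{lemma}[Stable zeros in one cube]\label{lem:cube}
Let $k$ be large, $\Lambda\ge k$, $Q\in\cQ$, and $p\in\{1,d\}$. Let $G:Q_2\to\R^p$, and let $T$ be an $\R^p$-valued trigonometric polynomial on $\T_Q$ with frequencies in $\{|\xi|_Q\le K\}$. Suppose that
\[
\|G\|_{C^2(Q_2)}\le\Lambda\qquad\text{and}\qquad\|G-T\|_{C^1(Q_2)}\le\Lambda^{-5}.
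\]

(i) If $p=d$, then $G$ has at most $d!\,\omega_d(2\pi)^{-d}v_QK^d$ zeros in $Q_1$ at which $\|(DG)^{-1}\|\le\Lambda$.

(ii) If $p=1$, then a closed geodesic of $\T_Q$ with unit tangent $e$ and length $L$ contains at most $KL/\pi$ points of $Q_1$ at which $G=0$ and $|\partial_eG|\ge\Lambda^{-1}$.

(iii) If $p=1$, then $S:=\{x\in Q_1:G=0,\ |\rd G|_Q\ge\Lambda^{-1/2}\}$ satisfies $\cH(S)\le(1+Ch)\,v_QK/(\pi\beta_d)$.
\end{lemma}

\begin{proof}
(i) Let $x$ be such a zero and let $D:=DG(x)$. The closed ball of radius $\Lambda^{-3}$ about $x$ lies in $Q_2$, and on it
\[
\|I-D^{-1}DG\|+\|I-D^{-1}DT\|\le C\Lambda^{-1}\le\tfrac12 .
\]
Thus $G$ is injective on the ball, so the zeros being counted are $\Lambda^{-3}$-separated. The map $y\mapsto y-D^{-1}T(y)$ is a $\frac12$-contraction on the ball and moves $x$ by at most $C\Lambda^{-4}$. Therefore $T$ has a nondegenerate zero within $2C\Lambda^{-4}$ of $x$, and distinct points $x$ give distinct zeros of $T$ on $\T_Q$.

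Let $h'=h+6\ell$ and $z_j=e^{2\pi\ri x_j/h'}$. The components of $T$ are Laurent polynomials in $z$. Their exponents lie in the ellipsoid $(h'/2\pi)\{|\xi|_Q\le K\}$, which has volume $\omega_d(2\pi)^{-d}v_QK^d$. Nondegenerate real zeros are isolated complex zeros, so the Bernstein--Kouchnirenko theorem gives the result.

(ii) The argument in (i), applied along the geodesic, associates distinct simple zeros of $T$ to the points being counted. The restriction of $T$ to the geodesic is a trigonometric polynomial of degree at most $KL/(2\pi)$, so it has at most $KL/\pi$ simple zeros.

(iii) We work in the frozen metric, which changes $\cH$ by a factor $1+O(h)$. The set $S$ is a compact subset of a hypersurface. At points of $S$ where $|n\cdot e|\ge\Lambda^{-1/2}$ we have $|\partial_eG|\ge\Lambda^{-1}$. By (ii) and \eqref{eq:area},
\[
\int_S\big(|n\cdot e|-\Lambda^{-1/2}\big)\,\rd\cH\le v_QK/\pi
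\]
whenever $e$ is the direction of a closed geodesic. These directions are dense, so the inequality holds for all unit vectors $e$. Averaging over $e$ gives $(\beta_d-\Lambda^{-1/2})\cH(S)\le v_QK/\pi$.
\end{proof}

Below, the components of $G$ are always members of a family of bandwidth $\rho$, or first derivatives of such members. We take $K=\rho K_Q$, then take $\Lambda$ to be a sufficiently large fixed power of $k$, and only then choose $B$ in Definition \ref{def:band}. Since $\|D^{-1}\|\le\|D\|^{d-1}/|\det D|$, a polynomial lower bound on the Jacobian is enough for Part (i).

\subsection{Step 3: The bounds on $Z$ and $V$}

Apply Lemma \ref{lem:cube}(i) with $G=\mathbf f$, and Lemma \ref{lem:cube}(iii) with $G=f$; the approximants are supplied by Lemma \ref{lem:decomp}. Summing over $Q$ by \eqref{eq:sum} gives the upper bounds on $Z$ and $V$. The same proof bounds $V$ for any family of bandwidth $1$.

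\subsection{Step 4: The bounds on $\nu$ and $z_0$}

\begin{lemma}[Approximation by a function with few extrema]\label{lem:extrema}
Let $(\cG_k)$ have bandwidth $\rho$ and let $A>0$. For large $k$ and every $F\in\cG_k$, there is a smooth $\widetilde F$ with $|F-\widetilde F|\le k^{-A}$ that has at most
\[
\tfrac12\rho^d\,d!\,W(k)+Ck^{d-1/5}
\]
local extrema on $M$, including those on $\partial M$.
\end{lemma}

\begin{proof}
Fix a smooth embedding $\iota:\widetilde M\to\R^q$ with $|\iota|\le1$. Put $\delta=k^{-A}$, and let $F_a:=F+a\cdot\iota$ for $|a|\le\delta$. By Lemma \ref{lem:decomp}, these functions form a family of bandwidth $\rho$.

We first choose $a$. Cover $\widetilde M$ by finitely many compact sets, each contained in a chart whose coordinates $y$ are $d$ of the components of $\iota$. In one such chart write $\iota=(y,\iota'')$ and $a=(a',a'')$. The point $y$ is critical for $F_a$ exactly when
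\[
a'=\Phi(y):=-\nabla_y(F+a''\cdot\iota''),
\]
and then $-D\Phi(y)$ is the Hessian of $F_a$. For fixed $a''$, the image under $\Phi$ of the part of the compact set where $|\det D\Phi|<\eta$ has measure at most $C\eta$. So the parameters $a$ that produce a critical point with Hessian determinant less than $\eta$ in modulus form a set of measure at most $C\eta\delta^{q-d}$.

The same argument on $\partial M$ excludes a set of measure at most $C\eta\delta^{q-d+1}$. The parameters for which $F_a$ has a critical point on $\partial M$ form a null set, since $\Phi(\partial M)$ is null. If $\eta=c\delta^d$ with $c$ small, some $a$ with $|a|\le\delta$ avoids all of these sets. Let $\widetilde F:=F_a$.

At a critical point the Hessian is a tensor, so the bound on its determinant holds, up to a constant, in the charts of Step 0. Lemma \ref{lem:cube}(i) with $G=(\partial_1\widetilde F,\dots,\partial_d\widetilde F)$, together with \eqref{eq:sum}, gives
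\[
\sum_jc_j\le\rho^d\,d!\,W(k)+Ck^{d-1/5}.
\]
To bound $b$, repeat this count on the closed manifold $\partial M$, taking $K_Q=k^{1+1/(20d)}$ for every cube. Only condition (a) is then needed, and we obtain $b\le Ck^{d-1+1/20}$. There are at most $c_0+c_d+b$ local extrema, so the result follows from \eqref{eq:morse}.
\end{proof}

Let $f\in\cB_k$ and $\delta=k^{-A}$. Apply Lemma \ref{lem:extrema} to $F=f$, with $\rho=1$ and accuracy better than $\delta/3$. Let $U$ be a component counted by $\nu(f,\delta)$, and suppose that $f>0$ on $U$. Then $\widetilde F\le4\delta/3$ on the boundary of $U$ relative to $M$, while $\widetilde F>5\delta/3$ somewhere in $U$. Hence $U$ contains a local maximum of $\widetilde F$. If $f<0$ on $U$, then $U$ contains a local minimum in the same way. This proves the upper bound in Theorem \ref{thm:courant}.

For $z_0$, apply the lemma to $F=|\mathbf f|^2$, with $\rho=2$ and accuracy better than $\delta^2/3$. Each component of $\{F<\delta^2\}$ that contains a zero of $F$ contains a local minimum of $\widetilde F$. This proves the last statement of Theorem \ref{thm:bezout}.

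\subsection{Step 5: Proof of Theorem \ref{thm:level}}

By \eqref{eq:deriv} we may assume that $|t|\le Ck^{d+1}$. The functions $F=\phi-t$ then form a family of bandwidth $1$, with $\|F\|_{C^3}\le k^{A_1}$ for $A_1:=d+5$. Put $A':=2A+A_1+1$. By Step 3, the part of $\{F=0\}$ where $|\nabla F|\ge k^{-A'}$ has measure $O(k)$. By \eqref{eq:sum}, it remains to show that, for each $Q\in\cQ$,
\[
S:=\{x\in Q\cap M:F=0,\ |\nabla F|<k^{-A'}\}\qquad\text{satisfies}\qquad\cH(S)\le Cv_QK_Q .
\]

On $S$ we have $|\Delta F|=k^2|t|\ge k^{-A}$, so the coordinate Hessian satisfies $\|D^2F\|\ge ck^{-A}$. The critical points in $S$ therefore lie in the union over $i$ of the sets $\{\partial_iF=0,\ |\rd\partial_iF|_Q\ge c'k^{-A}\}$. Lemma \ref{lem:cube}(iii) bounds the measure of each of these sets.

For the regular points, fix a finite set $\mathcal D$ of rational directions with the following property: for every nonzero covector $\zeta$ and nonzero quadratic form $H$, some $e\in\mathcal D$ satisfies
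\[
|\zeta(e)|\ge c|\zeta||e|\qquad\text{and}\qquad|H(e)|\ge c\|H\||e|^2 .
\]
Such a set exists by compactness, since the polynomial $\zeta(e)H(e)$ is not identically zero. We normalise so that $|e|_Q=1$. The regular part of $S$ is then covered by the sets $S^e$, $e\in\mathcal D$, on which $|n\cdot e|\ge c$ and $|\partial_e^2F|\ge\eta:=ck^{-A}$, for a smaller constant $c$.

Let $x\in S^e$. On the segment through $x$ with direction $e$ and radius $c'k^{-A-A_1}$ we have $|\partial_e^2F|\ge\eta/2$. So $\partial_eF$ has a zero $y\in Q_1$ on this segment, at distance at most $Ck^{A-A'}=Ck^{-A-A_1-1}$ from $x$. All the points $x$ that lead to the same $y$ lie on a segment on which $F$ is strictly convex or strictly concave, so there are at most two of them.

By Lemma \ref{lem:cube}(ii) with $G=\partial_eF$, each closed geodesic with direction $e$ thus meets $S^e$ in at most $2K_QL/\pi$ points. Now \eqref{eq:area} gives $\cH(S^e)\le Cv_QK_Q$, as required. \qed

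\section{Proof of the lower bounds in Theorems \ref{thm:courant}, \ref{thm:bezout}, and \ref{thm:volume}}\label{sec:lower}

Fix a small $\eps>0$. Constants in this section may depend on $\eps$.

\subsection{Step 1: The Euclidean model}

The mean of $|w\cdot e|$ over unit vectors $w$ is $\beta_d|e|$. Approximating this mean by a Riemann sum, we find nonzero $w_1,\dots,w_s\in\mathbb Q^d$ such that
\begin{equation}\label{eq:zonoid}
(1-2\eps)|e|\le\sum_j|w_j\cdot e|\le(1-\eps)|e|\qquad\text{for all }e\in\R^d .
\end{equation}
The zonotope $\mathcal Z$ then lies between the balls of radii $1-2\eps$ and $1-\eps$. For $1\le i\le d$, let
\[
S_i(y):=\Vol(M)^{-1/2}\prod_{j=1}^s\sin(w_j\cdot y+\theta_{ij}).
\]
These functions have a common period lattice, and their frequencies lie in $\mathcal Z$.

Choose the phases so that $\pi$ and all the $\theta_{ij}$ are linearly independent over $\mathbb Q$. Then any of the hyperplanes $\{w_j\cdot y+\theta_{ij}\in\pi\mathbb Z\}$ that pass through a common point have linearly independent normals. Indeed, a linear relation between the normals could be taken to be rational, and would give a rational relation between the phases and $\pi$.

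Families of these hyperplanes with independent normals $w_{j_1},\dots,w_{j_d}$ meet in a set of density $\pi^{-d}|\det(w_{j_1},\dots,w_{j_d})|$. Using \eqref{eq:zonotope}, we obtain three facts.
\begin{itemize}
\item[(M1)] The common zeros of $S_1,\dots,S_d$ have density $d!\,|\mathcal Z|/(2\pi)^d$. They are nondegenerate, since exactly one factor of each $S_i$ vanishes at each of them.
\item[(M2)] The nodal domains of $S_1$ are bounded convex polytopes, of density $|\mathcal Z|/(2\pi)^d$. Indeed, this is the density of the vertices of the arrangement. For a generic linear height function, each polytope has one lowest vertex, and each vertex is the lowest vertex of exactly one polytope.
\item[(M3)] The zero set of $S_1$ has measure $\sum_j|w_j|/\pi$ per unit volume, and $\nabla S_1\neq0$ almost everywhere on it. Averaging \eqref{eq:zonoid} over $e$ shows that $\sum_j|w_j|\ge(1-2\eps)/\beta_d$.
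\end{itemize}

\subsection{Step 2: Transplanting the model to $M$}

Let $\cQ'$ consist of the interior cubes that are contained in their set $M_i$. These cubes have disjoint interiors and total volume $\Vol(M)-O(h)$. For $Q\in\cQ'$, choose a linear map $A_Q$ with $|A_Qx|=|x|_Q$. Choose also a cut-off $0\le\chi_Q\le1$, supported in $Q$ and equal to one at distance at least $\ell$ from $\partial Q$, with $|\partial^\alpha\chi_Q|\le C_\alpha k^{|\alpha|/2}$. Let
\[
u_i:=\sum_{Q\in\cQ'}\chi_Q(x)\,S_i(kA_Qx),\qquad f_i:=\sum_{\mu_j\le k^2}\langle u_i,\phi_j\rangle\phi_j .
\]
Since $\|u_i\|_{L^2}\le1$, we have $f_i\in\cB_k$.

For large $k$, every frequency $\xi$ of $S_i(kA_Qx)$ satisfies $|\xi|_{g(x)}\le(1-\eps/2)k$ on $Q$. Lemma \ref{lem:elliptic} therefore applies whenever $\mu_j>k^2$, and gives $|\langle u_i,\phi_j\rangle|\le C_J\mu_j^{-J}$ for every $J$. By \eqref{eq:deriv} and Weyl's law,
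\begin{equation}\label{eq:close}
\|f_i-u_i\|_{C^1(M)}=O(k^{-\infty}).
\end{equation}

Pass to the variables $y=kA_Qx$. The sets $\{\chi_Q=1\}$ become parallelepipeds with sides of order $k^{3/4}$ and total volume $(1-o(1))\Vol(M)k^d$, and on them $f_i-S_i=O(k^{-\infty})$ in $C^1$. We discard a layer of fixed width along their boundaries; its volume is negligible. By periodicity, the following statements hold uniformly in what remains.

By the implicit function theorem, each zero in (M1) gives a distinct zero of $\mathbf f$. Its Jacobian in the variable $x$ is at least $ck^d$ in modulus. Thus $Z(\mathbf f,k^{-A})\ge\big((1-2\eps)^d-o(1)\big)d!\,W(k)$.

On the boundary of each polytope in (M2) we have $|f_1|<k^{-A}$ by \eqref{eq:close}, while $|f_1|\ge c$ somewhere inside it. Thus $\nu(f_1,k^{-A})\ge\big((1-2\eps)^d-o(1)\big)W(k)$.

In a period cell, choose finitely many disjoint compact pieces of $\{S_1=0,\ \nabla S_1\ne0\}$ that carry a fraction at least $1-\eps$ of the measure in (M3). Over each translate of these pieces, $\{f_1=0\}$ contains a nearby normal graph, on which $|\nabla_xf_1|\ge ck$. Thus $V(f_1,k^{-A})\ge(1-3\eps-o(1))\Vol(M)k/(\pi\beta_d)$.

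Since $\eps$ is arbitrary, the three lower bounds follow. \qed

\section{Proof of Theorem \ref{thm:threshold}}\label{sec:threshold}

As in \cite{BuLoSo:20}, we use a small, rapidly oscillating change of metric to break a degenerate ridge of $f$ into many nodal domains.

\subsection{Step 1: Reduction to a density statement}

For an integer $A\ge1$, let $\mathcal U_A$ be the set of metrics for which there exist
\begin{itemize}
\item a number $k\ge A$,
\item a combination $f$ of eigenfunctions with eigenvalues less than $k^2$, with $\|f\|_{L^2}<1$, and
\item a finite collection of more than $k^A$ compact sets with disjoint interiors, such that $f<0$ on the boundary of each and $f>\delta(k)$ somewhere in each.
\end{itemize}
For such a metric, $m_0(f,\delta(k))>k^A$. The set $\mathcal U_A$ is open in the $C^\infty$ topology. Indeed, the inequalities are strict, and the spectral projection below a number that is not an eigenvalue depends continuously on the metric, as a map into $C^0(M)$. By Baire's theorem, it suffices to show that each $\mathcal U_A$ is dense.

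\subsection{Step 2: The perturbed metric and its quasimodes}

Fix a metric $g$ and an integer $s\ge2d+4$. Choose coordinates $x=(x_1,x')$ with $g_{ij}(0)=\delta_{ij}$. Finite sums of eigenfunctions are dense in $C^\infty(M)$. Their jets of any given order at $0$ therefore form a dense linear subspace of a finite-dimensional space, and so fill it. Hence there is a finite sum $f=\sum_jc_j\phi_j$ with $\|f\|_{L^2}=\frac12$ and
\[
f(x)=-\kappa|x'|^2+O(|x|^{2s+6}),\qquad\kappa>0 .
\]
Let $\chi$ be a cut-off supported in the chart and equal to one near $0$. For large $L$, put
\[
\eps:=L^{-s},\qquad\psi:=\eps\chi\cos(Lx_1),\qquad g_L:=e^{2\psi}g .
\]
Then $g_L\to g$ in $C^{s-1}$, and the Laplacian of $g_L$ is $\Delta_L=e^{-2\psi}\big(\Delta+(d-2)\langle\nabla\psi,\nabla\,\cdot\,\rangle\big)$.

We look for quasimodes $\phi_j+w_j$ by solving the linearised equation
\begin{equation}\label{eq:lin}
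(\Delta+\mu_j)w_j=-(d-2)\langle\nabla\psi,\nabla\phi_j\rangle-2\mu_j\psi\phi_j
\end{equation}
with the ansatz $w_j=\eps\operatorname{Re}\big(e^{\ri Lx_1}\sum_{r\ge1}L^{-r}a_{j,r}\big)$. We have
\[
e^{-\ri Lx_1}(\Delta+\mu)\big(e^{\ri Lx_1}a\big)=-L^2g^{11}a+\ri L\big(2g^{1i}\partial_ia+(\Delta x_1)a\big)+(\Delta+\mu)a .
\]
The coefficients $a_{j,r}$ are thus determined recursively. They are smooth, independent of $L$, and supported in the support of $\chi$. Near $0$,
\[
a_{j,1}=\frac{\ri(d-2)\,g^{1i}\partial_i\phi_j}{g^{11}},\qquad
a_{j,2}=\frac{2\mu_j\phi_j+\ri\big(2g^{1i}\partial_ia_{j,1}+(\Delta x_1)a_{j,1}\big)}{g^{11}} .
\]
Keep finitely many terms, enough for \eqref{eq:lin} to hold up to $O(\eps^2)$ in $C^{2d}$. The terms omitted in the linearisation are quadratic in $\eps$, and we find that
\[
\big\|(\Delta_L+\mu_j)(\phi_j+w_j)\big\|_{C^{2d}}\le C\eps^2L^{2d+1}\le C\eps L^{-3}.
\]

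Let $\mu_*$ be the largest eigenvalue occurring in $f$, and let $\Pi_L$ be the spectral projection of $-\Delta_L$ onto $[0,\mu_*+1]$. On the range of $I-\Pi_L$, the inverse of $\Delta_L+\mu_j$ has norm at most one and commutes with $\Delta_L$. The metrics $g_L$ are bounded in $C^{2d+2}$, so elliptic regularity in $H^{2d}$ holds uniformly in $L$. By Sobolev embedding,
\begin{equation}\label{eq:fL}
f_L:=\Pi_L\sum_jc_j(\phi_j+w_j)=f+\sum_jc_jw_j+O(\eps L^{-3})\qquad\text{in }C^0(M).
\end{equation}

\subsection{Step 3: The new nodal domains}

Let $a_r:=\sum_jc_ja_{j,r}$. Near $0$ we have $|a_1|\le C|\nabla f|$. Since $\nabla f(0)=0$ and $\partial_1^2f(0)=0$, both $a_1$ and $\partial_1a_1$ vanish at $0$. Therefore
\[
a_2(0)=-2\Delta f(0)=4(d-1)\kappa .
\]
On the tube $\{|x_1|\le L^{-1/2},\ |x'|\le L^{-2}\}$ we have $\nabla f=O(L^{-2})$ and $f=-\kappa|x'|^2+O(\eps L^{-3})$. By \eqref{eq:fL}, uniformly on this tube,
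\[
f_L(x)=-\kappa|x'|^2+\eps L^{-2}\big(4(d-1)\kappa\cos(Lx_1)+o(1)\big).
\]

The planes $\cos(Lx_1)=-1$ cut at least $L^{1/2}/4$ closed cylinders out of the tube. For large $L$, the function $f_L$ is negative on their ends. It is also negative on their sides, since $\eps L^{-2}=o(L^{-4})$. At their centres, $f_L\ge\kappa L^{-s-2}$.

Set $k:=L^{1/(4A)}$. For large $L$ we have $k\ge A$, $k^2>\mu_*+1$, and $\|f_L\|_{L^2(g_L)}<1$. The number of cylinders exceeds $k^A=L^{1/4}$, and $\kappa L^{-s-2}=\kappa k^{-4A(s+2)}>\delta(k)$. Thus $g_L\in\mathcal U_A$. Since $s$ can be taken arbitrarily large, $\mathcal U_A$ is dense. \qed

\end{document}
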